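\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\un}{\mathbf{1}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Con}{\mathbf{Con}}
\newcommand{\Mot}{\mathbf{Mot}}
\newcommand{\Cyc}{\mathbf{Cyc}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Coh}{\operatorname{Coh}}
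\newcommand{\QCoh}{\operatorname{QCoh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TR}{\operatorname{TR}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\iso}{\xrightarrow{\sim}}

\newtheorem{Th}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Rm}[Th]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Reciprocity and cyclotomic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, on smooth schemes over any commutative ring, the failure of homotopy invariance of every finitary localizing invariant is a functor of topological Hochschild homology. The proof rests on a motivic form of Rosenlicht--Serre reciprocity.
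\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper applies the idea of reciprocity from \cite{rec,rec2} to localizing invariants, and determines what they can see beyond $\A^1$-homotopy theory.

In \cite{rec2}, Kahn, Saito and Yamazaki study presheaves with transfers over a field whose sections all have a \emph{modulus}. This means that the action of correspondences on a section over $X$ factors through a group of zero-cycles relative to some thickening of the boundary of $X$. The model is the theorem of Rosenlicht and Serre on maps from curves to commutative algebraic groups \cite[Ch.~III]{serre}. The purpose of the theory, continued in \cite{kmsy}, is to build motives which retain the phenomena destroyed by contracting the affine line. The examples in \cite[Cor.~3.2.5]{rec2} which are not $\A^1$-invariant all come from unipotent groups, differential forms and de Rham--Witt forms. One would like to know whether there are other such phenomena, and what happens over $\Z$.

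We answer this for the cohomology theories that are defined on categories of perfect complexes. Let $k$ be a commutative ring. A \emph{finitary localizing invariant} over $k$ is a functor $E$ from small $k$-linear stable categories to a presentable stable category, which preserves filtered colimits and sends exact sequences to fibre sequences. Algebraic $K$-theory with coefficients in an arbitrary dg category is an example. For a $k$-scheme $X$ we write $E(X)=E(\Perf X)$. There is a fibre sequence
\[
E^w(X)\to E(X)\to LE(X):=|E(X\times\Delta^\bullet)|,
\]
where $\Delta^\bullet$ is the algebraic simplex. The theory $LE$ is $\A^1$-invariant, and we call $E^w$ the \emph{wild part} of $E$.

There is a universal finitary localizing invariant $U$, with values in the category $\Mot$ of localizing motives \cite{bgt}. Let $\N\in\Mot$ be the reduced motive of the affine line. A \emph{cell object} is the colimit of a sequence $0=M_{a-1}\to M_a\to M_{a+1}\to\cdots$, for some $a\in\Z$, in which $M_j/M_{j-1}$ is a direct sum of copies of $\N[j]$. Let $\W^+\subset\Mot$ be the full subcategory of cell objects. On the other side, let $\Cyc^+$ be the category of bounded below $\THH(k)$-modules in cyclotomic spectra.

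We prove three theorems, for an arbitrary commutative ring $k$.

\begin{Th}[Th. \ref{t:main}]\label{T1}\
\begin{enumerate}
\item Topological Hochschild homology is an equivalence $\W^+\iso\Cyc^+$.
\item For every smooth $k$-scheme $X$, the wild motive $U^w(X)$ belongs to $\W^+$ and corresponds to $\THH(X)$.
\end{enumerate}
\end{Th}

\begin{Th}[Cor. \ref{c:factor}--\ref{c:hh}]\label{T2}
Let $E$ be a finitary localizing invariant over $k$.
\begin{enumerate}
\item There are an exact functor $\Phi_E$ on $\Cyc^+$ and a natural fibre sequence
\[
\Phi_E(\THH(X))\to E(X)\to LE(X)\qquad (X\text{ smooth over }k).
\]
\item If $E(k)\iso E(k[t])$, then $E$ is $\A^1$-invariant on all smooth $k$-schemes.
\item Let $X,Y$ be smooth. A $k$-linear exact functor $\Perf X\to\Perf Y$ which induces an equivalence on $\HH(-/k)$ induces an equivalence $E^w(X)\iso E^w(Y)$.
\end{enumerate}
\end{Th}

In equal characteristic one can say more.

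\begin{Th}\label{T3}
Let $E$ be a finitary localizing invariant over $k$ with values in spectra, and let $X$ range over smooth $k$-schemes.
\begin{enumerate}
\item (Cor. \ref{c:char0}). If $k=\Q$, there is a rational spectrum $V_E$ with an action of the circle $\bT$ such that $E^w(X)\simeq(\HH(X/\Q)\otimes V_E)_{h\bT}$. A similar formula holds over any $\Q$-algebra.
\item (Cor. \ref{c:charp}). If $k$ is an $\F_p$-algebra and $E$ has descent for Galois covers of degree $p$ of smooth schemes, then $E(X)/p\simeq\Phi_E(\THH(X))/p$.
\end{enumerate}
\end{Th}

Thus the wild part of every such theory is cyclic homology with coefficients in characteristic zero, and is a functor of $\THH$ in general. Theorem \ref{T3} (2) is a counterpart at $p$ of the rigidity theorem of Suslin and Voevodsky \cite{sv}, with $\THH$ in the role of \'etale cohomology. It complements the fact that the wild part vanishes after inverting $p$, proved in \cite{sosnilo} for localizing invariants and in \cite[Cor.~3.2.6]{rec2} for reciprocity sheaves. No resolution of singularities is used. Smoothness cannot be dropped (Corollary \ref{c:converse}).

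The proof combines two facts. Reciprocity expresses morphisms out of the motive of a smooth scheme through the $K$-theory of thickened divisors. For the affine line these divisors are the nilpotent thickenings $\Spec k[x]/x^n$ of the point at infinity, and there relative $K$-theory is relative $\TC$ by the theorem of Dundas, Goodwillie and McCarthy.

\begin{Rm}
The closest earlier work is that of Efimov \cite{efimov}. He proves that $\Mot$ is rigid, that $\A^1$-localization is smashing, and that $\N$ and $U^w(k)$ corepresent $\TR$ and $\TC$ on connective rings. The statement on $\TR$ uses McCandless \cite{mccandless}, who also shows that the reduced $\THH$ of the affine line corepresents $\TR$ on cyclotomic spectra; see also \cite{an}. So Theorem \ref{T1} (1) is close to known results. The method of trace-class morphisms comes from \cite{efimov}, and Proposition \ref{p:rs} is a variant of the duality behind his computation of the $K$-homology of smooth schemes. The new point is Theorem \ref{T1} (2), with Theorems \ref{T2} and \ref{T3}.

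For the $K$-theory of rings, statements like Theorem \ref{T2} (2) follow from the work of van der Kallen \cite{vdk} and Davis \cite{davis}. A relation between $NK$ and Hochschild homology in characteristic zero is proved in \cite{chww}.
\end{Rm}

\subsection*{Scope}
The transfers in this paper are given by perfect complexes, whereas those of \cite{rec2} are given by cycles. We do not prove the analogous classification for the categories of \cite{rec2,kmsy}. We also say nothing new about the $\A^1$-invariant part $LE$, except in Theorem \ref{T3} (2).

\subsection*{Notation and conventions}
Categories are $\infty$-categories, $\Hom$ denotes mapping spectra, and tensor products are derived. Schemes are quasi-compact and quasi-separated, and $\Sm$ is the category of smooth $k$-schemes. A spectrum is $n$-connective if $\pi_i=0$ for $i<n$. A \emph{connective algebra} is a connective associative dg $k$-algebra. We write $C_m\subset\bT$ for the subgroup of order $m$.

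\section{Review of basic definitions and results}

\subsection{Localizing motives}
Let $\Cat_k$ be the category of small idempotent complete $k$-linear stable categories. For the following, see \cite{bgt,bgt2,hss,efimov}.

\begin{prop}\label{p:mot}\
\begin{enumerate}
\item There is a symmetric monoidal finitary localizing invariant $U:\Cat_k\to\Mot=\Mot_k$ through which every finitary localizing invariant $E$ factors uniquely by a colimit preserving functor. This functor is symmetric monoidal if $E$ is.
\item The unit $\un$ is compact, and $\Hom(\un,U(\sC))$ is the non-connective $K$-theory of $\sC$.
\end{enumerate}
\end{prop}

We denote the functor in (1) again by $E$. A ring map $k_0\to k$ induces a symmetric monoidal colimit preserving functor $\Mot_{k_0}\to\Mot_k$, which we call base change. By \cite{tt}, $U$ satisfies Zariski descent, and $U(\P^r)\simeq\un^{\oplus(r+1)}$.

\begin{definition}
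Put
\[
\N=\cofib(\un\to U(k[t])),\qquad \T_m=\cofib(\un\to U(k[x]/x^m)).
\]
Let $\W\subset\Mot$ be the localizing subcategory generated by the $\N\otimes U(X)$ for $X\in\Sm$. Let $\Con\subset\Mot$ be the thick subcategory generated by the motives of connective algebras.
\end{definition}

The two maps from $\un$ are split injective. The category $\Con$ is stable under tensor products and base change. By Zariski descent it contains $U(Y)$ for every $k$-scheme $Y$.

\subsection{The wild part}
Let $\bL=|U(\Delta^\bullet)|$, a commutative algebra in $\Mot$. For $M\in\Mot$ put $M^w=\fib(M\to M\otimes\bL)$. Then
\[
LE(X)=E(U(X)\otimes\bL),\qquad E^w(X)=E(U(X)^w).
\]

\begin{lemma}\label{l:wild}\
\begin{enumerate}
\item For $M\in\W$ and $M'\in\Mot$ we have $\Hom(M,M'\otimes\bL)=0$.
\item For $X\in\Sm$ we have $U(X)^w\in\W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The usual simplicial homotopy shows that $LU$ is $\A^1$-invariant, so $\N\otimes\bL=0$. Hence $M\otimes\bL=0$ for $M\in\W$. Any morphism from $M$ to an $\bL$-module factors through $M\otimes\bL$, which gives (1).

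The object $U(X)^w[1]$ is the colimit of the objects $\cofib(U(X)\to U(X\times\Delta^r))$. Each of them is the direct sum of the $\N\otimes U(X\times\A^s)$ for $0\le s<r$. This gives (2).
\end{proof}

\subsection{Cyclotomic modules}
We use cyclotomic spectra in the sense of \cite{ns}: spectra $C$ with a $\bT$-action and equivariant maps $\varphi_p:C\to C^{tC_p}$ for all primes $p$. Their mapping spectra are the equalizers
\begin{equation}\label{eq:hom}
\operatorname{Eq}\Big(\Hom_\bT(C',C)\rightrightarrows\prod_p\Hom_\bT(C',C^{tC_p})\Big).
\end{equation}
For $C'=\bS$ this is the integral $\TC(C)$. Let $\Cyc$ be the category of $\THH(k)$-modules in cyclotomic spectra. Its colimits are computed on underlying spectra.

The functor $\THH:\Cat_k\to\Cyc$ is a symmetric monoidal finitary localizing invariant \cite{bgt2,ns,amn}. It therefore gives maps
\[
\theta(M,M'):\Hom_{\Mot}(M,M')\to\Hom_{\Cyc}(\THH(M),\THH(M')),
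\]
and $\theta(\un,U(\sC))$ is the cyclotomic trace $K(\sC)\to\TC(\sC)$.

\begin{thm}\label{t:dgm}
For $B\in\Con$ and $m\ge1$, the map $\theta(\un,B\otimes\T_m)$ is an equivalence.
\end{thm}

\begin{proof}
We may assume $B=U(R)$ with $R$ a connective algebra. The map is then the trace on the relative theories of $R[x]/x^m\to R$. By \cite[Th.~7.0.0.2]{dgm}, the trace is an equivalence on relative theories for any map of connective ring spectra which is surjective on $\pi_0$ with nilpotent kernel. The groups $K_i$ for $i\le0$ are unchanged by such a map. For the comparison of the two definitions of integral $\TC$, see \cite[\S II.6]{ns}.
\end{proof}

\begin{lemma}[cf. \cite{elmanto}]\label{l:thhL}
We have $\THH(\bL)=0$. Hence $\THH(M^w)\simeq\THH(M)$ for all $M\in\Mot$.
\end{lemma}

\begin{proof}
The ring $\pi_0\THH(\bL)$ is the cokernel of the map $k[t]\to k$, $f\mapsto f(1)-f(0)$, which is zero.
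\end{proof}

\section{Moduli and reciprocity for motives}

\subsection{Morphisms with a modulus}

\begin{definition}\label{d:mod}\
\begin{enumerate}
\item An object $B\in\Mot$ is a \emph{modulus} for a morphism $f:G\to G'$ if there are morphisms $e:G\otimes B\to\un$ and $\delta:\un\to B\otimes G'$ such that $f$ is homotopic to
\[
G\xrightarrow{1\otimes\delta}G\otimes B\otimes G'\xrightarrow{e\otimes1}G'.
\]
\item Let $\sB$ be a class of objects. A motive \emph{has reciprocity with respect to $\sB$} if it is the colimit of a sequence $G_0\to G_1\to\cdots$ in which every morphism has a modulus in $\sB$.
\end{enumerate}
\end{definition}

The morphisms which admit some modulus are the trace-class morphisms used in \cite{efimov}. For us it matters which $B$ can be taken. If $f_1,f_2$ have moduli $B_1,B_2$, then $f_1\otimes f_2$ has modulus $B_1\otimes B_2$. Hence, if $M_i$ has reciprocity with respect to $\sB_i$ for $i=1,2$, then $M_1\otimes M_2$ has reciprocity with respect to $\{B_1\otimes B_2\mid B_i\in\sB_i\}$. Both notions are preserved by base change.

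\begin{lemma}\label{l:compare}
Let $M$ have reciprocity with respect to $\sB$, and let $M'\in\Mot$. If $\theta(\un,B\otimes M')$ is an equivalence for all $B\in\sB$, then so is $\theta(M,M')$.
\end{lemma}

\begin{proof}
Let $f:G\to G'$ have modulus $B\in\sB$. Then $f^*$ factors as
\[
\Hom(G',M')\to\Hom(\un,B\otimes M')\to\Hom(G,M'),
\]
by the maps $g\mapsto(1\otimes g)\delta$ and $h\mapsto(e\otimes1)(1\otimes h)$. As $\THH$ is symmetric monoidal, there is a compatible factorization in $\Cyc$, and $\theta$ is an equivalence on the middle term. Hence $f^*$ induces zero from the kernel of $\pi_*\theta(G',M')$ to that of $\pi_*\theta(G,M')$, and likewise on cokernels.

Write $M=\colim G_n$ as in Definition \ref{d:mod}, and let $\Theta_n$ be the cofibre of $\theta(G_n,M')$. By the above, $\Theta_{n+2}\to\Theta_n$ is zero on homotopy groups. So $\lim\Theta_n=0$ by the Milnor sequence. This limit is the cofibre of $\theta(M,M')$, because $\THH$ preserves colimits.
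\end{proof}

\subsection{The theorem of Rosenlicht--Serre}
In Proposition \ref{p:rs} and Corollary \ref{c:rs}, the ring $k$ is regular noetherian, $P$ is smooth and projective over $k$, and $Z\subset P$ is an effective Cartier divisor. We view $nZ$ as a closed subscheme and put $\sG_n=D^b(\Coh nZ)$. By the Artin--Rees lemma, push-forward gives an equivalence
\begin{equation}\label{eq:colim}
\colim_n\sG_n\iso\Perf_Z(P)
\end{equation}
onto the category of perfect complexes supported on $Z$; see \cite[\S2]{orlov}.

\begin{prop}\label{p:rs}
The object $U(nZ)$ is a modulus for $U(\sG_n)\to U(\sG_{2n})$. Hence $U(\Perf_Z(P))$ has reciprocity with respect to $\Con$.
\end{prop}

\begin{proof}
We construct $e$ and $\delta$ in $\Cat_k$. Since $nZ$ is proper and $k$ is regular, we have a functor
\[
e:\sG_n\otimes\Perf(nZ)\to\Perf(k),\qquad (V,Q)\mapsto R\Gamma(nZ,V\otimes Q).
\]

For $m\ge n$, let $Y_m$ be the derived product $nZ\times_k mZ$. The external product
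\[
\boxtimes:\Perf(nZ)\otimes\sG_{2n}\to\QCoh(Y_{2n})
\]
is fully faithful. Indeed, adjunction and the projection formula give
\[
\Hom(Q\boxtimes V,Q'\boxtimes V')\simeq\Hom\big(V,\Hom(Q,Q')\otimes_kV'\big),
\]
and $\Hom(Q,Q')$ is perfect over $k$, so it can be taken outside. We identify $\Perf(nZ)\otimes\sG_{2n}$ with its image, a thick subcategory.

Let $\delta\in\QCoh(Y_{2n})$ be the structure sheaf of the graph of $nZ\hookrightarrow2nZ$. We claim that $\delta$ lies in this subcategory. Let $D_m$ be the pull-back to $Y_m$ of the structure sheaf of the diagonal of $P\times_kP$. It is perfect because $P$ is smooth. Its underlying complex is $\sO_{nZ}\otimes_{\sO_P}\sO_{mZ}$, so its only homology sheaves are
\[
H_0(D_m)=\sO_{nZ},\qquad H_1(D_m)=\sO_{nZ}(-mZ).
\]
Let $\iota:Y_n\to Y_{2n}$ be the inclusion. The restriction $D_{2n}\to\iota_*D_n$ is the identity of $\delta$ on $H_0$. On $H_1$ it is induced by $\sO_P(-2nZ)\subset\sO_P(-nZ)$, so it is zero. The connecting morphism $\delta\to H_1(\iota_*D_n)[2]$ factors through this zero map, and hence vanishes. Thus $\delta$ is a direct summand of $\iota_*D_n$. Now $D_n$ lies in $\Perf(Y_n)=\Perf(nZ)\otimes\Perf(nZ)$, so $\iota_*D_n$ lies in $\Perf(nZ)\otimes\sG_{2n}$. This proves the claim.

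By the projection formula, the functor $(e\otimes1)(1\otimes\delta):\sG_n\to\sG_{2n}$ is $V\mapsto\pr_{2*}(\pr_1^*V\otimes\delta)$, which is push-forward along $nZ\hookrightarrow2nZ$. The last assertion follows from \eqref{eq:colim}, with $n$ running through the powers of $2$.
\end{proof}

The next statement is not needed below, but it explains our terminology. It is the analogue of the condition in \cite[Def.~2.2.4]{rec2}, with relative $K_0$ in place of zero-cycles with modulus.

\begin{cor}\label{c:rs}
Let $X=P\setminus Z$, let $E$ be a finitary localizing invariant with values in spectra, and let $a\in\pi_iE(X)$. There is an $n$ with the following property. For $S\in\Sm$ and $\sF\in\Perf(X\times S)$ with support proper over $S$, the image of $a$ in $\pi_iE(S)$ under the integral transform with kernel $\sF$ depends only on the class of $\sF$ in $K_0(P\times S,nZ\times S)$.
\end{cor}

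\begin{proof}
Put $H_n=\cofib(U(\sG_n)\to U(P))$ and $J_n=\fib(U(P)\to U(nZ))$. By \eqref{eq:colim} we have $U(X)=\colim H_n$, so $a$ lifts to $\pi_iE(H_n)$ for some $n$. The pairing $e$ and the pairing $R\Gamma(P,-\otimes-)$ on $\Perf(P)$ are compatible by the projection formula. They induce $H_n\otimes J_n\to\un$. The extension of $\sF$ by zero vanishes on $nZ\times S$, and its class is a morphism $\un\to J_n\otimes U(S)$. The resulting morphism $H_n\to U(S)$ is the composite of $H_n\to U(X)$ and the integral transform.
\end{proof}

From now on, $k$ is again arbitrary.

\begin{cor}\label{c:line}
The motive $\N[-1]$ has reciprocity with respect to $\{\T_m\mid m\ge1\}$.
\end{cor}

\begin{proof}
By base change we may assume $k=\Z$. Take $P=\P^1$ and $Z=\infty$, so that $nZ=\Spec k[x]/x^n$. Let $\gamma:U(\sG_n)\to\un$ be induced by $R\Gamma$, and let $G_n$ be its fibre. The object $\sO_Z$ gives a section of $\gamma$. So $U(\sG_n)=\un\oplus G_n$, compatibly with $n$.

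The classes of $\sO_P$ and $\sO_Z$ give an equivalence $\un\oplus\un\simeq U(P)$. Dividing the first two terms of the cofibre sequence
\[
U(\Perf_Z(P))\to U(P)\to U(\A^1)
\]
by the summand given by $\sO_Z$, we get $\colim G_n\simeq\fib(\un\to U(\A^1))=\N[-1]$.

The restriction of $e$ to $U(\sG_n)\otimes\un\subset U(\sG_n)\otimes U(nZ)$ is $\gamma$. Hence the restriction of $e$ to $G_n\otimes U(nZ)$ factors through $G_n\otimes\T_n$. This factorization and the projection of $\delta$ to $\T_n\otimes G_{2n}$ exhibit $\T_n$ as a modulus for $G_n\to G_{2n}$.
\end{proof}

\subsection{Smooth schemes}
A smooth scheme need not come with a smooth compactification. We get around this by embedding it in affine space.

\begin{prop}\label{p:smooth}
For $X\in\Sm$, the motive $U(X)$ lies in the thick subcategory generated by the motives which have reciprocity with respect to $\Con$.
\end{prop}

\begin{proof}
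Call this subcategory $\mathcal R$. It contains $\un$, whose identity has modulus $\un$, and it is stable under base change.

First let $X\subset\A^r$ be the open subset where a polynomial $f$ is invertible. By base change we may assume that $f$ is the generic polynomial of some degree, and that $k$ is the polynomial ring over $\Z$ on its coefficients. Then $X=\P^r\setminus Z$ for an effective Cartier divisor $Z$. So $U(X)$ is the cofibre of $U(\Perf_Z(\P^r))\to U(\P^r)$, and lies in $\mathcal R$ by Proposition \ref{p:rs}. By Zariski descent, $\mathcal R$ contains the motive of every quasi-compact open subset of $\A^r$.

For general $X$, we may assume by descent and base change that $X=\Spec A$ and that $k$ is noetherian. Write $A=R/I$ with $R=k[x_1,\dots,x_r]$. By the first step, $\mathcal R$ contains
\[
U(\Perf_X(\A^r))=\fib\big(U(\A^r)\to U(\A^r\setminus X)\big).
\]
So it is enough to find a left inverse of $i_*:\Perf(A)\to\Perf_X(\A^r)$.

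Let $\hat R$ be the $I$-adic completion of $R$. As $A$ is smooth, the map $\hat R\to A$ has a $k$-algebra section $\sigma$. Consider the functor $\rho:\Perf_X(\A^r)\to D(A)$ which extends scalars to $\hat R$ and then restricts along $\sigma$. We have $\rho i_*\simeq\mathrm{id}$, since $A\otimes_R\hat R=A$. The perfect $R$-module $A$ has support $X$, so it generates $\Perf_X(\A^r)$ as a thick subcategory \cite{thomason}. Hence $\rho$ takes values in $\Perf(A)$.
\end{proof}

\section{Relation with cyclotomic modules}

\subsection{Statement of the result and consequences}

\begin{thm}\label{t:main}\
\begin{enumerate}
\item The category $\W^+$ is a thick subcategory of $\Mot$, and $\THH:\W^+\to\Cyc^+$ is an equivalence.
\item For $X\in\Sm$, the motives $U(X)^w$ and $\N\otimes U(X)$ belong to $\W^+$. In particular, $\W$ is the localizing subcategory generated by $\N$.
\item If $M\in\W^+$ and $\THH(M)$ is $a$-connective, then $M$ has a cell structure whose cells are $\N[j]$ with $j\ge a$.
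\end{enumerate}
\end{thm}

Together with Lemma \ref{l:thhL}, this contains Theorem \ref{T1}. It is proved in \S\S\ref{s:lemmas} and \ref{s:proof}. In the following corollaries, $E$ is a finitary localizing invariant over $k$ and $NE(X)=E(\N\otimes U(X))$.

\begin{cor}\label{c:factor}
There are an exact functor $\Phi_E$ on $\Cyc^+$ and equivalences $E^w(X)\simeq\Phi_E(\THH(X))$ for $X\in\Sm$, natural for all morphisms between the motives $U(X)$.
\end{cor}

\begin{proof}
Let $\Phi_E$ be the inverse equivalence $\Cyc^+\to\W^+$ followed by $E$.
\end{proof}

\begin{cor}\label{c:test}\
\begin{enumerate}
\item If $NE(k)=0$, then $NE(X)=0$ and $E(X)\iso LE(X)$ for all $X\in\Sm$.
\item If a morphism $E\to E'$ induces $NE(k)\iso NE'(k)$, then it induces $E^w(X)\iso E'^w(X)$ for all $X\in\Sm$.
\item If $E$ takes values in spectra and $NE(k)$ is $n$-connective, then so is $NE(X)$ for all affine $X\in\Sm$.
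\end{enumerate}
\end{cor}

\begin{proof}
A colimit preserving functor which kills $\N$ kills $\W$. This gives (1), and (2) follows by passing to the cofibre. For (3), note that $\THH(\N\otimes U(X))$ is connective, and use Theorem \ref{t:main} (3).
\end{proof}

\begin{cor}\label{c:hh}
Let $X,Y\in\Sm$. If a morphism $U(X)\to U(Y)$ induces an equivalence on $\HH(-/k)$, then it induces $E^w(X)\iso E^w(Y)$.
\end{cor}

\begin{proof}
The cofibre $C$ of $\THH(X)\to\THH(Y)$ is bounded below, and $C\otimes_{\THH(k)}k=0$. Since $\pi_0\THH(k)=k$, this tensor product has the same lowest homotopy group as $C$. So $C=0$, and Corollary \ref{c:factor} applies.
\end{proof}

Suppose that $k$ is a $\Q$-algebra. The Tate constructions $C^{tC_p}$ vanish for $C\in\Cyc$, so $\Cyc$ is the category of $\bT$-equivariant modules over $\THH(k)=\HH(k/\Q)$. The object $\Gamma=\THH(k)\otimes\bT_+$ corepresents the forgetful functor. It is therefore a compact generator, and $\Cyc$ is the category of right modules over the connective ring $\Lambda=\End(\Gamma)$.

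\begin{cor}\label{c:char0}
Let $k$ be a $\Q$-algebra and let $E$ take values in spectra. There is a left $\Lambda$-module $V_E$ such that
\[
E^w(X)\simeq\HH(X/\Q)\otimes_\Lambda V_E
\]
naturally in $X\in\Sm$. For $k=\Q$, the right hand side is $(\HH(X/\Q)\otimes V_E)_{h\bT}$.
\end{cor}

\begin{proof}
Let $G\in\W^+$ correspond to $\Gamma$, so that $\End(G)=\Lambda$. The functor $\Psi:\Cyc\to\Mot$, $C\mapsto C\otimes_\Lambda G$, preserves colimits, and $\THH\circ\Psi\simeq\mathrm{id}$.

By \eqref{eq:T} below, $\THH(\N)$ is a countable direct sum of copies of $\Gamma$. So $G$ is a retract of $\N$, and $\Psi\THH(\N)$ is a retract of a direct sum of copies of $\N$. It therefore lies in $\W^+$. As it has the same $\THH$ as $\N$, it is equivalent to $\N$. It follows that $\Psi\circ\THH$ sends cell objects to cell objects. Hence $\Psi$ maps $\Cyc^+$ to $\W^+$, and is the inverse of $\THH$ there. Take $V_E=E(G)$.
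\end{proof}

\begin{cor}\label{c:charp}
Let $k$ be an $\F_p$-algebra, let $E$ take values in spectra and let $X\in\Sm$. Suppose that $E$ has descent for the Artin--Schreier cover $\A^1_X\to\A^1_X$. Then $LE(X)/p=0$, and so $E(X)/p\simeq\Phi_E(\THH(X))/p$.
\end{cor}

\begin{proof}
We first show that $E^w$ always has descent for this cover, by a nilpotence argument of the kind used in \cite{cmnn}. Let $G=\Z/p$. Call an object with $G$-action in an idempotent complete stable category \emph{nilpotent} if it lies in the thick subcategory generated by induced objects. The homotopy fixed points of a nilpotent object exist and are preserved by every exact functor, because this holds for induced objects.

Work over $\F_p$. Let $G$ act on $B=\F_p[t]$ by $t\mapsto t+1$, and put $A=B^G$. The category $\Cyc$ is $\Z$-linear, since $\tau_{\ge0}\TC(\F_p)=\Z_p$ \cite[\S IV.4]{ns}. Let $u:\Z[-2]\to\Z$ be a generator of $H^2(G,\Z)$. Its cofibre is a two-term complex of free $\Z[G]$-modules. The equivariant morphism $u\otimes\THH(B)$ is multiplication by the image of $u$ in
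\[
\pi_{-2}\big(\TC(B)^{hG}\big)=\pi_{-2}\TC(A)=0.
\]
Here we use flat descent for $\TC$ \cite[\S3]{bms}, and the fact that $\TC$ of an $\F_p$-algebra is $(-1)$-connective \cite[\S2]{cmm}. So $\THH(B)$ is a retract of $\THH(B)\otimes_\Z\cofib(u)$, and is nilpotent in $\Cyc^+$. Its fixed points are $\THH(A)$, again by descent.

By Theorem \ref{t:main}, $U(B)^w$ is nilpotent with fixed points $U(A)^w$. Now base change to $k$, tensor with $U(X)$ and apply $E$. This proves descent for $E^w$.

Thus $LE$ also has descent for the cover. By $\A^1$-invariance, the spectrum $F=LE(X)/p$ satisfies $F\iso F^{BG}$. It is a $p$-local module over $K(\F_p)$, hence a $\Z$-module by \cite{quillen}. The reduced chain complex of $BG$ has $\Z/p[1]$ as a direct summand, so $\Hom_\Z(\Z/p,F)=0$. Thus $p$ is both invertible and nilpotent on $F$, and $F=0$.
\end{proof}

Over a field, Theorem \ref{t:main} (2) characterizes smoothness.

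\begin{cor}\label{c:converse}
Let $k$ be a field and $X$ an affine $k$-scheme of finite type. Then $\N\otimes U(X)\in\W^+$ if and only if $X$ is smooth.
\end{cor}

\begin{proof}
Suppose that $\N\otimes U(X)\in\W^+$. Then $\N^{\otimes r}\otimes U(X)\in\W$ for all $r\ge1$. The invariant $K(\bar k\otimes_k-)$ kills $\N$, hence $\W$. So $X_{\bar k}$ is $K_n$-regular for all $n$. By the known cases of Vorst's conjecture \cite{chw,kst}, an affine scheme of finite type over an algebraically closed field with this property is regular.
\end{proof}

\subsection{Preliminary lemmas}\label{s:lemmas}
The two lemmas of this subsection are essentially known; compare \cite{mccandless,an}. We include proofs. Let $T$ be the reduced $\THH$ of the spherical monoid ring $\bS[t]$. As a spectrum with $\bT$-action,
\begin{equation}\label{eq:T}
T=\bigoplus_{m\ge1}\Sigma^\infty_+(\bT/C_m),\qquad\text{and}\qquad\THH(\N)=\THH(k)\otimes T.
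\end{equation}
The Frobenius $\varphi_p$ is induced by the $p$-th root $\bT/C_m\iso(\bT/C_{pm})^{C_p}$ \cite[\S IV.3]{ns}.

\begin{lemma}\label{l:onto}
Let $C\in\Cyc$ be connective. Every element of $\pi_0C$ is in the image of $\pi_0$ of some morphism $\THH(\N)\to C$.
\end{lemma}

\begin{proof}
By \eqref{eq:hom} and \eqref{eq:T}, $\Hom_\Cyc(\THH(\N),C)$ is the limit of the spectra
\[
H_r=\operatorname{Eq}\Big(\prod_{m\le r}C^{hC_m}\rightrightarrows\prod_{pm\le r}(C^{tC_p})^{hC_m}\Big).
\]
The components of index $(p,m)$ of the two maps are $\varphi_p$ on the $m$-th factor and the canonical map on the $pm$-th factor. The projection to $H_1=C$ is evaluation at the class of $t$. The fibre of $H_r\to H_{r-1}$ is the fibre of
\[
C^{hC_r}\to\prod_{p\mid r}(C^{tC_p})^{hC_{r/p}}.
\]
As $C$ is bounded below, the target is $C^{tC_r}$, by \cite[Lemma II.4.1]{ns} applied to each Sylow subgroup. So the fibre is $C_{hC_r}$, which is connective. Hence $\pi_0\lim H_r\to\pi_0C$ is surjective.
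\end{proof}

\begin{lemma}\label{l:conn}
If $C\in\Cyc$ is $n$-connective, then $\TC(C\otimes_{\THH(k)}\THH(\T_m))$ is $(n-1)$-connective.
\end{lemma}

\begin{proof}
Let $D$ be the cyclotomic spectrum in question. The weight decomposition of the cyclic bar construction of the pointed monoid $\{0,1,x,\dots,x^{m-1}\}$ gives
\[
D=\bigoplus_{w\ge1}C\otimes B_w.
\]
Here $B_w$ is a finite pointed $\bT$-CW complex whose only fixed point is the base point, and the connectivity of $B_w$ tends to infinity with $w$ \cite{hm}. So the sum is also a product.

As $D$ is $n$-connective, the profinite completion of $\TC(D)$ is $(n-1)$-connective \cite[\S2]{cmm}. It remains to bound $\Hom(\Q,\TC(D))$, the fibre of the completion map. Each $D^{tC_p}$ is $p$-complete \cite[Lemma I.2.9]{ns}, so \eqref{eq:hom} gives
\[
\Hom(\Q,\TC(D))=\Hom(\Q,D)^{h\bT}=\prod_w\big(\Hom(\Q,C)\otimes B_w\big)^{h\bT}.
\]
The spectrum $\Hom(\Q,C)$ is rational and $(n-1)$-connective. Rationally, $B_w$ is a finite complex of free $\bT$-cells. Hence the factor of index $w$ is $(\Hom(\Q,C)\otimes B_w)_{h\bT}[1]$, which is $n$-connective.
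\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:proof}
Call $M'\in\Mot$ \emph{good} if $\theta(\un,M'\otimes B\otimes\T_m)$ is an equivalence for all $B\in\Con$ and $m\ge1$. The good objects form a thick subcategory. By Theorem \ref{t:dgm}, it contains $\Con$.

\begin{prop}\label{p:key}
If $M\in\W$ and $M'$ is good, then $\theta(M,M')$ and $\theta(M,M'^w)$ are equivalences.
\end{prop}

\begin{proof}
By Lemmas \ref{l:wild} (1) and \ref{l:thhL}, the two maps are equivalent, so we treat the first. The objects $M$ for which it is an equivalence form a localizing subcategory. By Proposition \ref{p:smooth}, it suffices to treat $M=\N[-1]\otimes M_1$, where $M_1$ has reciprocity with respect to $\Con$. By Corollary \ref{c:line}, this $M$ has reciprocity with respect to
\[
\{B\otimes\T_m\mid B\in\Con,\ m\ge1\}.
\]
Now apply Lemma \ref{l:compare}.
\end{proof}

\begin{lemma}\label{l:cellgood}
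Cell objects are good.
\end{lemma}

\begin{proof}
Let $I$ be a set, and let $R_I$ be the $k$-algebra obtained by adjoining a unit to $\bigoplus_Ik[t]$. It is the filtered union of the algebras $k\times k[t]^J$ for finite $J\subset I$. So $U(R_I)\simeq\un\oplus\bigoplus_IU(k[t])$. Hence $\bigoplus_I\N$ lies in $\Con$, and is good.

Let $M=\colim M_j$ be a cell object. By the above, each $M_j$ is good. Fix $m$ and a connective algebra $R$, and put $Q=U(R)\otimes\T_m$. For every $j$, the cofibre $\Theta$ of $\theta(\un,M\otimes Q)$ is also the cofibre of $\theta(\un,M/M_j\otimes Q)$.

The spectrum $\THH(M/M_j\otimes U(R))$ is $(j+1)$-connective. By Lemma \ref{l:conn}, the target of $\theta(\un,M/M_j\otimes Q)$ is $j$-connective. Since $\un$ is compact and $M_l/M_j$ is good, its source is
\[
\colim_l\TC\big(\THH(M_l/M_j\otimes Q)\big),
\]
which is $j$-connective for the same reason. So $\Theta$ is $j$-connective for all $j$, and vanishes.
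\end{proof}

\begin{lemma}\label{l:realize}
Every $a$-connective $C\in\Cyc$ is equivalent to $\THH(M)$ for a cell object $M$ with cells in degrees $\ge a$.
\end{lemma}

\begin{proof}
We construct objects $M_j$ and compatible morphisms $\THH(M_j)\to C$ whose fibres $F_j$ are $j$-connective. We start with $M_{a-1}=0$.

Given $M_j$, Lemma \ref{l:onto} provides a morphism $\bigoplus_I\THH(\N)[j]\to F_j$ which is surjective on $\pi_j$. By Proposition \ref{p:key} and Lemma \ref{l:cellgood}, its composite with $F_j\to\THH(M_j)$ comes from a morphism $\bigoplus_I\N[j]\to M_j$. Let $M_{j+1}$ be the cofibre of the latter. The map to $C$ extends to $\THH(M_{j+1})$, with fibre
\[
F_{j+1}=\cofib\Big(\bigoplus_I\THH(\N)[j]\to F_j\Big).
\]
This fibre is $(j+1)$-connective. The colimit $M$ of the $M_j$ satisfies $\THH(M)\simeq C$.
\end{proof}

We can now conclude. Let $\W'\subset\W$ be the full subcategory of those $M'$ for which $\THH(M')$ is bounded below and $\theta(M,M')$ is an equivalence for all $M\in\W$. It is a thick subcategory, and by definition $\THH:\W'\to\Cyc^+$ is fully faithful.

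By Proposition \ref{p:key} and Lemma \ref{l:cellgood}, we have $\W^+\subset\W'$. By Lemma \ref{l:realize}, the functor $\W^+\to\Cyc^+$ is essentially surjective. Hence $\W^+=\W'$, which proves (1). Lemma \ref{l:realize} then gives (3).

Finally, let $X\in\Sm$. The motives $U(X)$ and $\N\otimes U(X)$ lie in $\Con$, so they are good and their $\THH$ is bounded below. By Lemma \ref{l:wild} (2) and Proposition \ref{p:key}, both $U(X)^w$ and $\N\otimes U(X)$ lie in $\W'$. This proves (2).\qed

\end{document}
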